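\documentclass[11pt,reqno]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title{Complete hypersurfaces with zero scalar curvature\\ and finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X:M\to\R^{n+1}$, $n\ge3$, be a complete hypersurface with zero scalar curvature and with mean curvature $H\in L^n(M)$. We prove that if $X$ is an embedding, then $M$ is a hyperplane or a Schwarzschild hypersurface. Nothing is assumed about the ellipticity of the Jacobi operator, the number of ends or their asymptotics. If $X$ is only an immersion and $M$ is not a hyperplane, we prove the optimal bound $\int_M|H|^ndv\ge|\Sp^n|/(2^{n-1}(n-2))$, which is attained only by the Schwarzschild hypersurfaces.
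\end{abstract}

\section{Introduction}

Let $X:M\to\R^{n+1}$ be an $n$-dimensional hypersurface with shape operator $A$ and principal curvatures $k_1,\dots,k_n$. We write $H=\frac1n\sum_ik_i$ for the mean curvature and $H_3$ for the third mean curvature. The scalar curvature is $n^2H^2-|A|^2$, and it vanishes exactly on the critical points of $\int_MH\,dv$. For such a hypersurface $|A|=n|H|$, and we say that $M$ has \emph{finite total curvature} if $\int_M|H|^ndv<\infty$.

The Jacobi operator of this variational problem is
$$J_s=-\Box-\tr(PA^2),\qquad \Box f=\tr(P\nabla^2f),\qquad P=nHI-A,$$
where $\Box$ is the operator of Cheng and Yau \cite{CY}. It is elliptic only where $H_3\ne0$ (cf. \cite{HL}). For this reason $H_3\neq0$ is a common hypothesis in the subject. It appears, for instance, in the estimate of Li and Wang \cite[Theorem 1.4]{LW} for the second eigenvalue of the Jacobi operator of the same equation $|A|=n|H|$ in the unit sphere.

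The basic non-flat examples are the rotational ones, which are isometric to the spatial Schwarzschild manifolds (see Example 3.1). Hounie and Leite characterized them in analogy with Schoen's theorem \cite{Sc} on the catenoid.

\begin{thm}[see \cite{HL}]
Let $M$ be a complete embedded hypersurface in $\R^{n+1}$ with zero scalar curvature and $H_3\ne0$. If $M$ has two ends and is regular at infinity, then $M$ is rotational.
\end{thm}

Here regularity at infinity means that each end is a graph with an asymptotic expansion modelled on the rotational examples. Huang and Wu \cite{HW} later studied the sign of $H$ and the mass of asymptotically flat hypersurfaces without assuming ellipticity.

Gap theorems for the total curvature were obtained under additional hypotheses by Li, Xu and Zhou \cite{LXZ} and by Bai and Luo \cite{BL}. Zhou recently removed those hypotheses, with a threshold that comes from the Michael--Simon inequality.

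\begin{thm}[see Theorem 1.1 in \cite{Z}]
For $n\ge3$ there is $\beta_n>0$ such that every complete hypersurface in $\R^{n+1}$ with zero scalar curvature and $\|H\|_{L^n}<\beta_n$ is a hyperplane.
\end{thm}

We classify all embedded examples with finite total curvature, and we find the optimal constant in Theorem 1.2.

\begin{thm}
Let $M$ be a complete embedded hypersurface in $\R^{n+1}$, $n\ge3$, with zero scalar curvature and finite total curvature. Then $M$ is a hyperplane or a Schwarzschild hypersurface.
\end{thm}

\begin{thm}
Let $M$ be a complete immersed hypersurface in $\R^{n+1}$, $n\ge3$, with zero scalar curvature and finite total curvature. If $M$ is not a hyperplane, then it has a finite number $k\ge2$ of ends, and
\begin{equation}\label{gap}
\int_M|H|^ndv\ge(k-1)\frac{|\Sp^n|}{2^{n-1}(n-2)}.
\end{equation}
Equality holds if and only if $M$ is a Schwarzschild hypersurface.
\end{thm}

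Theorem 1.3 contrasts with the theory of minimal surfaces in $\R^3$, where embedded examples of finite total curvature are plentiful.

The main difficulty is the degeneracy of the equation. Every cylinder over a plane curve is a solution, so small total curvature on a ball gives no pointwise bound for $|A|$. We use instead an exact differential form, which shows that quotients of components of the Gauss map have no compact regular level sets (Lemma 3.2). This forces the normal to converge on each end. We then prove that each end is planar or asymptotic to a Schwarzschild end (Lemma 3.9), so that ellipticity near infinity becomes a conclusion. Finally we carry Alexandrov reflection through the points where ellipticity fails.

\section{Preliminaries}

All hypersurfaces are smooth and connected, have zero scalar curvature, and $n\ge3$. Points of $\R^{n+1}$ are written $(x,x_{n+1})$, and $C,c$ denote positive constants. For a local unit normal $\nu$ we put
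$$A=-d\nu,\qquad\sigma=\tr A=nH,\qquad V=\tr(PA^2).$$
Since $|A|=|\sigma|$, the zeros of $H$ are the zeros of $A$. If $\sigma\ge0$, then
\begin{equation}\label{P}
0\le P\le2\sigma I,\qquad \big|\min_ik_i\big|^3\le V\le2\sigma^3.
\end{equation}
For a unit vector $\eta$, the number $\ip{P\eta}{\eta}$ is the trace of $A$ on $\eta^\perp$. It vanishes only if $A=\sigma\,\eta\otimes\eta$. We call a point \emph{elliptic} if $P$ is definite there, which is equivalent to $V\ne0$. Near an elliptic point $M$ is real analytic, by elliptic regularity. Differentiating $|A|^2=\sigma^2$ gives $\tr(P\nabla_YA)=0$ for every $Y$. With the Codazzi equations we get
\begin{equation}\label{box}
\dv P=0,\qquad\Box X=0,\qquad\Box\nu=-V\nu,\qquad\Box|X|^2=2(n-1)\sigma.
\end{equation}

At a local maximum of $\ip Xa+\varepsilon|X|^2$, $\varepsilon>0$, the operator $A$ would be definite, which is impossible. Hence $M$ is not compact, and it has the \emph{convex hull property}: on a compact domain, every height function attains its extrema on the boundary.

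For a symmetric matrix $B$ with trace-free part $B^\circ$ let
$$F(B)=\frac{\tr B}{n}-\frac{|B^\circ|}{\sqrt{n(n-1)}}.$$
The function $F$ is concave, Lipschitz, positively homogeneous and nondecreasing, and $F(B+tI)=F(B)+t$. The equation $F(A)=0$ means $\sigma=|A|$. If it holds and $A\ne0$, then $F$ is smooth near $A$ with derivative $P/((n-1)\sigma)$, and therefore
\begin{equation}\label{conc}
F(B)\le\frac{\tr(PB)}{(n-1)\sigma}\quad\text{for all }B.
\end{equation}
The shape operator of the graph of $u$, for the upward normal, is represented by $A(Du,D^2u)$, where
$$A(p,B)=(1+|p|^2)^{-1/2}(I+p\otimes p)^{-1/2}B(I+p\otimes p)^{-1/2}.$$
We call $u\in C^2$ \emph{admissible} if $F(A(Du,D^2u))=0$. The scalar curvature of any graph is $\dv Y[u]$, where (see \cite{La})
\begin{equation}\label{Y}
Y[u]=\frac{\Delta u\,Du-D^2u\,Du}{1+|Du|^2}.
\end{equation}

\begin{lem}[cf. \cite{HL}]
Let $\tilde f\le f$ be admissible on a ball or a closed half-ball centred at $x_0$. If their graphs are tangent at $x_0$ and the graph of $f$ is elliptic there, then $\tilde f=f$ near $x_0$.
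\end{lem}
\begin{proof}
By concavity, $0\le F(A(D\tilde f,D^2f))+a^{ij}(\tilde f-f)_{ij}$, where $(a^{ij})$ is continuous and positive definite near $x_0$. The first term is $O(|D\tilde f-Df|)$. The strong maximum principle and Hopf's lemma apply.
\end{proof}

We shall use the following two results.

\begin{thm}[Savin, see Theorem 1.1 in \cite{Sa}]
Let $\Psi(B,p,x)$ be nondecreasing in $B$, with $\Psi(0,0,x)=0$. Assume that for $|B|,|p|\le\delta$ it is uniformly elliptic and bounded in $C^2$. There is $c>0$, depending only on these data, such that every solution of $\Psi(D^2w,Dw,x)=0$ in $B_1$ with $|w|\le c$ satisfies $\|w\|_{C^{2,1/2}(B_{1/2})}\le\delta$.
\end{thm}

\begin{thm}[Huang--Wu, see Theorem 4 in \cite{HW}]
Consider a complete embedded orientable hypersurface with nonnegative scalar curvature. Assume that outside a compact set it consists of finitely many graphs over exterior domains of hyperplanes, of functions $u$ which have a limit in $[-\infty,\infty]$ and satisfy $Du\to0$ at infinity. Then $H$ does not change sign.
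\end{thm}

\section{An example and some lemmas}

\begin{ex}
A radial function $u(r)$ is a solution exactly when $r^{n-2}u'^2/(1+u'^2)$ is a constant $\mu\geq0$, by \eqref{Y}. For $\mu>0$ we obtain $\pm G_\mu$ up to a constant, where
$$G_\mu'(r)=\Big(\frac{\mu}{r^{n-2}-\mu}\Big)^{1/2},\qquad G_\mu(\mu^{1/(n-2)})=0.$$
The graphs of $\pm G_\mu$ form a complete embedded hypersurface diffeomorphic to $\Sp^{n-1}\times\R$. Any congruent copy of it is called a \emph{Schwarzschild hypersurface}. Its principal curvatures are $2H,\dots,2H,-(n-2)H$ with $H>0$, so all its points are elliptic. Its Gauss map is a diffeomorphism onto $\Sp^n$ minus two points. Hence it gives equality in \eqref{gap}.

If a complete hypersurface $M$ is rotational near an elliptic point, then it is a Schwarzschild hypersurface. Indeed, an open part of $M$ is mapped into such a hypersurface $\Sigma$. The set of points having a neighbourhood mapped into $\Sigma$ is open. It is also closed, because its limit points are elliptic and $M$ is analytic near them. So $M$ covers $\Sigma$, which is simply connected.

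We put $\alpha=2-n/2$ and fix $G(r)$ with $G'=r^{\alpha-1}$. The function $G=G(|x|)$ satisfies $F(D^2G)=0$, and $F'(D^2G)$ is positive definite with constant eigenvalues.
\end{ex}

The next lemma needs neither ellipticity nor a sign of $H$.

\begin{lem}
Let $a,b\in\R^{n+1}$, and suppose that $\ip\nu b>0$ on an open subset of $M$. Then no regular level set of $\ip\nu a/\ip\nu b$ in this subset has a compact component.
\end{lem}
\begin{proof}
Let $S$ be such a component. Subtracting a multiple of $b$ from $a$, we may assume that $f=\ip\nu a$ vanishes on $S$. Along $S$ the vector $a$ is tangent to $M$ and $\nabla f=-Aa\ne0$. So $\sigma$ has a fixed sign on $S$, and $P$ is semidefinite with that sign. Put $\eta=\nabla f/|\nabla f|$.

Consider the $(n-1)$-form
$$\theta(v_1,\dots,v_{n-1})=\sum_{i<j}\det(a,b,v_1,\dots,d\nu(v_i),\dots,d\nu(v_j),\dots,v_{n-1}).$$
It is a constant multiple of $d\det(a,b,\nu,d\nu,dX,\dots,dX)$, with $n-3$ copies of $dX$. Hence $\int_S\theta=0$. Since $\sum_{i<j}k_ik_j=0$, we have $\sum_{i<j,\ i,j\ne l}k_ik_j=-(\sigma-k_l)k_l$. Evaluating on a principal frame shows that, along $S$, the form $\theta$ is the contraction of the volume form of $M$ with $\pm\ip\nu bPAa$. Thus
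$$\int_S\ip\nu b\,|\nabla f|\,\ip{P\eta}\eta=0,$$
and so $A=\sigma\,\eta\otimes\eta$ along $S$. For an orthonormal frame $e_i$ of $S$, the Codazzi equations now give
$$0=\tr(P\nabla_\eta A)=\sigma\sum_i\ip{(\nabla_{e_i}A)e_i}\eta=\sigma^2\sum_i\ip{\nabla_{e_i}\eta}{e_i}.$$
As $A$ vanishes on $TS$, we conclude that $S$ is a closed minimal submanifold of $\R^{n+1}$. This is impossible.
\end{proof}

We write $B(p,R)$ for intrinsic balls.

\begin{lem}
For each $\tau\in(0,\frac1{100})$ there is $\varepsilon>0$ with the following property. If $M$ is complete and $\int_{B(p,R)}|A|^n\le\varepsilon^n$, then the tangent hyperplanes on $B(p,R/16)$ make an angle at most $\tau$ with $T_pM$.
\end{lem}
\begin{proof}
Let $s(q)$ be the largest radius such that on $B(q,s(q))$ the angle with $T_qM$ is at most $\tau$. It has a positive lower bound on compact sets. Suppose that $s(p)<R/16$. Starting from $p$, replace $q$ by a point of $B(q,8s(q))$ where $s<s(q)/2$, as long as there is one. The process stops at a point $q$ such that, with $s_0=s(q)$, we have $B(q,8s_0)\subset B(p,R)$ and $s\ge s_0/2$ on this ball.

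On this ball the angle with $T_qM$ is at most $17\tau$. So the ball contains the graph of a function $u$ over $B_{4s_0}\subset T_qM$ with $|Du|\le1$. Choose $\rho\in(2s_0,4s_0)$ with $\rho\int_{\partial B_\rho}|D^2u|^n\le C\varepsilon^n$. Morrey's inequality on the $(n-1)$-dimensional sphere gives $\osc_{\partial B_\rho}u_i\le C\varepsilon$. By Lemma 3.2 and Sard's theorem, $u_i=-\nu_i/\nu_{n+1}$ attains its extrema over $\bar B_\rho$ on the boundary. Hence $|Du|\le C\varepsilon$ on $B_\rho$. For small $\varepsilon$ this gives $s(q)\ge2s_0$, a contradiction.
\end{proof}

For minimal submanifolds the next lemma goes back to Anderson \cite{An}. Properness and finite topology were recently obtained for all complete immersions with $A\in L^n$ in \cite{FT}. We also need the convergence of the normal.

\begin{lem}
Let $M$ be complete with finite total curvature. Then $X$ is proper, and outside a compact set $M$ consists of finitely many graphs, over exteriors of balls in hyperplanes, of functions $u$ with $Du\to0$ at infinity.
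\end{lem}
\begin{proof}
Let $r$ be the intrinsic distance from a point $o$ with $X(o)=0$. By Lemma 3.3, for each $t<1$ the oscillation of the tangent hyperplane on $B(p,t\,r(p))$ tends to zero as $r=r(p)\to\infty$. So these balls are graphs with slope $o(1)$. Let $q$ lie on a minimizing geodesic from $o$ to $p$, at distance $tr$ from $p$. Then
$$|X(p)-X(q)|=(t-o(1))r,\quad\ip{X(p)-X(q)}{\nu(p)}=o(r),\quad|X(q)|\le(1-t)r.$$
Letting $t\to1$ we get $|X|/r\to1$ and $\ip X\nu/r\to0$. So $X$ is proper, and $|X|$ has no critical points outside a compact set. There are finitely many ends, each foliated by connected closed hypersurfaces $S_R\subset\{|X|=R\}$.

Fix an end, a point $p\in S_R$, and the orthogonal projection $\pi$ onto the linear hyperplane $T_pM$. For fixed $L$ and large $R$, every path of length at most $LR$ that starts at $\pi X(p)$ and stays in the annulus $\{R/2\le|y|\le2R\}$ lifts through $\pi X$. Along the lift the tangent hyperplane turns by $o(1)$. The annulus is compact and simply connected, so for a suitable $L$ these lifts define a graph over it with slope $o(1)$ and height $o(R)$. This graph contains $S_R$. Hence $S_R$ is a sphere, $\nu$ is globally defined on the end, and $\osc_{S_R}\nu\to0$.

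Let $\delta>0$ be small, and take $R$ with $\osc_{S_{R'}}\nu\le\delta$ for all $R'\ge R$. Put $b=\nu(p)$ with $p\in S_R$. Suppose there is a first $R'>R$ such that $|\nu(q)-b|=10\delta$ for some $q\in S_{R'}$. Let $a$ be the unit vector along the component of $\nu(q)$ orthogonal to $b$. The function $\ip\nu a/\ip\nu b$ is defined between $S_R$ and $S_{R'}$. It is at most $2\delta$ on $S_R$ and at least $8\delta$ on $S_{R'}$. This contradicts Lemma 3.2.

Thus $\nu$ has a limit. Far out, the projection along this limit is a proper local diffeomorphism. It covers the exterior of a ball, which is simply connected, so it is injective there.
\end{proof}

We now study a single end. Let $u$ be a non-constant smooth function on $E=\{|x|>R_0\}$ whose graph has zero scalar curvature, with $Du\to0$. Let $U$ be a component of $\{H\ne0\}$. Replacing $u$ by $-u$, we assume $H>0$ on $U$.

Following an idea in \cite{HW}, we discard the other components. The matrix $\mathbf 1_UD^2u$ is locally Lipschitz, since $D^2u=0$ on $E\cap\partial U$, and its derivative $\mathbf 1_UD^3u$ is totally symmetric. As $E$ is simply connected, there is $v\in C^{2,1}_{\rm loc}(E)$ with
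$$D^2v=\mathbf 1_UD^2u,\qquad v=u\ \text{ on }U.$$
The function $v$ is admissible, it is smooth where $D^2v\neq0$, and \eqref{box} holds almost everywhere on its graph. We put $m(r)=\max_{|x|=r}v$.

\begin{lem}
We have $Dv\to0$ at infinity. The function $m$ is nondecreasing, and it is strictly increasing for large $r$.
\end{lem}
\begin{proof}
Let $\ell$ be affine and $m_\ell(r)=\max_{|x|=r}(v-\ell)$. Suppose that $r_1<r_2$ and $m_\ell(r_1)>m_\ell(r_2)$. For large $N$, the function $\log(v-\ell-m_\ell(r_2))+N|x|^2$ has a local maximum in $r_1<|x|<r_2$. There $D^2v$ is negative definite on $x^\perp$, contrary to $P\ge0$. So $m_\ell$ is nondecreasing.

If $m_\ell$ is constant on $[r_1,r_2]$, then $v-\ell$ is constant on $R_0<|x|<r_2$, by $H\ge0$ and the strong maximum principle. This is impossible once that annulus meets $U$. In particular $v$ is not affine near infinity, so $U$ meets all large spheres. On such a sphere $Dv$ is locally constant off $\bar U$ and equals $Du$ on $\bar U$. Hence $Dv\to0$.
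\end{proof}

We enlarge $R_0$ so that $v$ is defined near $\bar E$ and $|Dv|\le1/2$. On the graph of $v$ let $h=x_{n+1}$ and $z=|\nabla h|^2=1-\nu_{n+1}^2\le1/5$. From \eqref{box},
\begin{equation}\label{z}
\nabla z=2\nu_{n+1}A\nabla h,\qquad\Box z=2\nu_{n+1}^2V-2\ip{PA\nabla h}{A\nabla h}\ge2(1-2z)V\ge V.
\end{equation}
The following estimates adapt arguments of Korevaar \cite{K}, Trudinger \cite{T} and Trudinger--Wang \cite{TW}.

\begin{lem}
{\rm(i)} If $\bar B_\rho(x_0)\subset E$, then $\rho|Dv(x_0)|\le C\osc_{B_\rho(x_0)}v$.

{\rm(ii)} If $\rho>R_0$ and $|x|/\rho$ lies in a fixed compact subset of $(1,4)$, then
$$|v(x)-m(4\rho)|+\rho|Dv(x)|\le C\big(m(4\rho)-m(2\rho)\big).$$
\end{lem}
\begin{proof}
(i) We may assume $x_0=0$, $\rho=1$ and $0\le h\le\omega$, where $\omega=\osc v>0$. Let $\chi=1-|x|^2$ and $\varphi(h)=-\frac13\log(2\omega-h)$, so that $\varphi''=3\varphi'^2$ and $\varphi'\ge1/(6\omega)$. At a maximum of $\log z+2\log\chi+\varphi(h)$ we have
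$$\nabla z/z=-\varphi'\nabla h-2\nabla\chi/\chi.$$
It suffices to bound $\varphi'\chi\sqrt z$ at this point. If it exceeds $4$, then $\ip{\nabla z}{\nabla h}<0$, so $\ip{A\nabla h}{\nabla h}<0$ by \eqref{z}. Hence $\sigma>0$, the function $v$ is smooth nearby, and $\ip{P\nabla h}{\nabla h}\ge\sigma z$. Since $\Box\chi\ge-2(n-1)\sigma$, applying $\Box$ gives
$$0\ge(\varphi''-2\varphi'^2)\ip{P\nabla h}{\nabla h}-C\sigma\chi^{-2}\ge\sigma(\varphi'^2z-C\chi^{-2}).$$

(ii) On $\rho<|x|<4\rho$, the function $f=m(4\rho)-v\ge0$ is a supersolution of the uniformly elliptic operator $\dv((1+|Dv|^2)^{-1/2}D\,\cdot\,)$. The weak Harnack inequality bounds its mean on smaller annuli by $C(m(4\rho)-m(2\rho))$. In a ball $B$, let $d$ be the distance to $\partial B$ and let $x_1$ maximize $d^nf$. By (i), $f\ge f(x_1)/2$ on a ball of radius $cd(x_1)$. So $d^nf\le C\int_Bf$. This bounds $f$, and then (i) bounds $Dv$.
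\end{proof}

Since $\dv Y[v]=0$, the outward flux $\Phi$ of $Y[v]$ through the sphere $|x|=r$ does not depend on $r$.

\begin{lem}
The function $v$ is bounded above or bounded below.
\end{lem}
\begin{proof}
Suppose that $v$ is not bounded above. We show that $\Phi>0$. Choose $y$ with $v(y)$ very large. Let $B=B_{R_0}$ and $B'=B-y$, and outside these balls put
$$d(x)=v(x+y)-v(x),\qquad v_s=v+sd\quad(0\le s\le1).$$
Then $d\to0$ at infinity, $d$ is very large on $\partial B$, and $\osc_{\partial B'}d$ is bounded independently of $y$. So we can choose $0<t_1<t_2<\min_{\partial B}d$ with $[t_1,t_2]\cap d(\partial B')=\emptyset$. Let $\zeta$ be smooth, equal to $0$ below $t_1$ and to $1$ above $t_2$, with $\zeta'>0$ in between. Extend $\zeta(d)$ by constants to $B$ and $B'$. By the divergence theorem,
\begin{equation}\label{Q}
Q:=\int\ip{Y[v_1]-Y[v_0]}{D\zeta(d)}\,dx=\Phi\cdot\big(1-\zeta(d)|_{B'}\big)\in\{0,\Phi\}.
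\end{equation}

Let $g_s$ be the metric of the graph of $v_s$, let $W=1+|Dv_s|^2$, and let $T_s$ be the $g_s$-trace of $D^2v_s$ on $(Dd)^\perp$. Differentiating \eqref{Y} gives
$$\ip{\partial_sY[v_s]}{Dd}=\frac2W|\nabla d|_{g_s}^2T_s+\sum_{i,j}d_i\,\partial_j\Big(\frac{(v_s)_id_j-(v_s)_jd_i}{W}\Big).$$
After multiplication by $\zeta'(d)$, the last term integrates to zero by skew-symmetry. The restriction of $g_s$ to $(Dd)^\perp$ does not depend on $s$. So $T_s=(1-s)T_0+sT_1$, and $T_0,T_1\ge0$ because $P\ge0$.

For small $\varepsilon>0$, the function $\zeta(d)+\varepsilon|x|^2$ has an interior maximum in a large ball. At this point $\zeta'(d)>0$, $Dd\ne0$, and $D^2d$ is negative definite on $(Dd)^\perp$. Hence $T_0>T_1\ge0$ there. Thus $Q>0$, and \eqref{Q} gives $\Phi>0$.

If $v$ is not bounded below, we take $v(y)$ very negative and exchange $v_0$ and $v_1$. The same argument gives $\Phi<0$. The two cases exclude each other.
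\end{proof}

\begin{lem}
We have $m(r)\le Cr^{3/4}$.
\end{lem}
\begin{proof}
By Lemma 3.7 we may assume that $v$ is bounded below. Then $w=h-\inf v\ge0$ and $\Box w=0$. Let $\chi\geq0$ be smooth, zero near $\partial E$ and equal to $1$ near infinity. Let $\zeta$ be smooth and convex, zero near $0$, with $0\le\zeta'\le1$. Since $z\to0$, the function $\zeta(z)$ vanishes near infinity. By \eqref{z},
$$\int\chi w\,\zeta'(z)V\le\int\chi w\,\Box\zeta(z)=\int\zeta(z)\,\Box(\chi w)\le C,$$
where $C$ does not depend on $\zeta$. Let $\zeta'\to1$ on $(0,\infty)$. As $A=0$ almost everywhere on $\{z=0\}$, we obtain $\int wV<\infty$. By \eqref{P}, the function
$$I(\xi)=\int_{R_0}^\infty\big(w\,(v_{rr})_-^3\big)(s\xi)\,s^{2}\,ds$$
is integrable on $\Sp^{n-1}$. Here $(\cdot)_-$ denotes the negative part.

Suppose that $\vartheta=v_r(r\xi)>0$, and let $r'>r$ be the first radius on this ray at which $v_r=\vartheta/2$. On $[r,r']$ we have $w\ge\vartheta(s-r)/2$. H\"older's inequality gives
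$$\frac\vartheta2\le I(\xi)^{1/3}\Big(\int_r^\infty\frac{ds}{s\sqrt{\vartheta(s-r)/2}}\Big)^{2/3}=C\,I(\xi)^{1/3}(\vartheta r)^{-1/3}.$$
So $v_r(r\xi)\le CI(\xi)^{1/4}r^{-1/4}$, and the mean of $v_+$ on $|x|=r$ is at most $Cr^{3/4}$. The local maximum estimate for subsolutions of the operator in Lemma 3.6(ii) completes the proof.
\end{proof}

\begin{lem}
Let $u$ be smooth on the exterior of a ball, with $Du\to0$ and with a graph of zero scalar curvature. Then either $u$ is constant, or there are $\mu>0$ and a choice of sign such that, as $r=|x|\to\infty$,
\begin{equation}\label{asy}
\pm Du=\sqrt\mu\,DG+o(r^{1-n/2}),\qquad\pm D^2u=\sqrt\mu\,D^2G+o(r^{-n/2}).
\end{equation}
\end{lem}
\begin{proof}
Let $u$ be non-constant, and let $v$ be as above. It suffices to prove \eqref{asy} for $v$, since then $U$ contains a neighbourhood of infinity.

Put $b_j=m(2^{j+1})-m(2^j)$. For large $j$ we have $0<b_j=o(2^j)$, so there is a unique $\mu_j>0$ with $G_{\mu_j}(2^{j+1})-G_{\mu_j}(2^j)=b_j$. With $c_0=G(2)-G(1)$,
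\begin{equation}\label{bj}
b_j=(c_0+o(1))\sqrt{\mu_j}\,2^{j\alpha}.
\end{equation}
Define $\tilde\mu_j$ in the same way from the interval $[2^j,2^{j+2}]$. By Lemma 2.1 and vertical translation,
\begin{equation}\label{bar}
v(x)-m(2^j)\le G_{\tilde\mu_j}(|x|)-G_{\tilde\mu_j}(2^j)\quad\text{for }2^j\le|x|\le2^{j+2}.
\end{equation}
Taking $|x|=2^{j+1}$ gives $\mu_j\le\tilde\mu_j\le\mu_{j+1}$. Consider the functions
$$w_j(x)=\frac{v(2^jx)-m(2^j)}{b_j}.$$
They satisfy $F(A(2^{-j}b_jDw_j,D^2w_j))=0$. So each locally uniform limit is a viscosity solution of $F(D^2w)=0$.

\smallskip
\emph{Step 1. Along any sequence on which $\mu_{j+1}/\mu_j\to1$, we have $w_j\to\hat G:=(G-G(1))/c_0$ in $C^2_{\rm loc}(1<|x|<4)$.}

By Lemma 3.6(ii), a subsequence converges locally uniformly to some $w$. By \eqref{bar} we have $w\le\hat G$, with equality at a point of the sphere $|x|=2$. By \eqref{conc}, $w-\hat G$ is a subsolution of the uniformly elliptic linear operator with coefficients $F'(D^2G)$. Hence $w=\hat G$.

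Let $\hat G_j$ be the corresponding rescaling of $G_{\mu_j}$. It solves the same equation as $w_j$ and converges smoothly to $\hat G$. The equation for $w_j-\hat G_j$ therefore satisfies the hypotheses of Theorem 2.2 with uniform data. This gives a local $C^{2,1/2}$ bound, and so $C^2$ convergence.

Computing the flux along such a sequence, we find
\begin{equation}\label{flux}
\Phi=(n-1)|\Sp^{n-1}|\,\mu_j\,(1+o(1)).
\end{equation}

\emph{Step 2. The sequence $\mu_j$ is bounded.}

Otherwise $\mu_j\to\infty$, and \eqref{flux} shows that $\liminf\mu_{j+1}/\mu_j>1$. By \eqref{bj} there is $\gamma>0$ with $b_{j-i}\le C2^{-i(\alpha+\gamma)}b_j$ whenever $i\geq0$ and $j-i$ is large. By Lemma 3.8, $2^{-7j/8}b_j\to0$. So for infinitely many $j$ we have $b_{j+i}\le2^{7i/8}b_j$ for all $i\ge0$. By Lemma 3.6(ii), a subsequence of these $w_j$ converges on $\R^n\setminus\{0\}$ to a solution $w$ with
$$|Dw|\le C|x|^{\alpha-1+\gamma}\quad(|x|\le1),\qquad|Dw|\le C|x|^{-1/8}\quad(|x|\ge1).$$
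Its maxima on $|x|=1$ and $|x|=2$ are $0$ and $1$, so it is not constant.

Fix $y\ne0$ and $\varepsilon>0$, and put
$$w^\varepsilon(x)=w(x)+\varepsilon\big(G(|x|)+G(|x+y|)+|x|^2\big).$$
Since $F$ is concave and homogeneous, $F(D^2w^\varepsilon)\ge2\varepsilon$ in the viscosity sense away from $0$ and $-y$. Near these two points, $w^\varepsilon-w(\cdot+y)$ increases along outgoing rays, because $\varepsilon G'$ dominates all the other derivatives. By the comparison principle for a strict subsolution and a supersolution \cite{CIL}, its supremum over a large ball $B_L$ is attained on $\partial B_L$. Letting $\varepsilon\to0$ and then $L\to\infty$, we get $w(x)\le w(x+y)$. As $y$ is arbitrary, $w$ is constant. This is a contradiction.

Thus $\mu_j$ increases to some $\mu\in(0,\infty)$. Step 1 now applies to the whole sequence and gives \eqref{asy}.
\end{proof}

We say that an end has \emph{type} $+$ or $-$ according to the sign in \eqref{asy}. Far out on such an end all points are elliptic, and $\pm H>0$ for the upward normal. Moreover $\pm u$ is strictly increasing along rays, and it tends to $+\infty$ if $n=3,4$ and to a finite limit if $n\ge5$.

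\section{Proofs of Theorem 1.3 and Theorem 1.4}

In both theorems Lemmas 3.4 and 3.9 apply to every end. Suppose first that $M$ has only one end. Then \eqref{asy} would contradict the convex hull property, since $\pm u$ increases along rays. So the end lies in a hyperplane, and by the convex hull property so does $M$. Being complete, $M$ is that hyperplane. From now on we assume that $M$ has $k\ge2$ ends.

\medskip
\noindent{\bf Proof of Theorem 1.3:}
\emph{Step 1. The ends.} The limit hyperplanes of the ends are parallel. Otherwise the traces of two ends on a large sphere would be $C^1$-close to distinct great spheres, and would meet. We take these hyperplanes horizontal.

Suppose that $M$ contains $\{x_{n+1}=t,\ |x|\ge\rho\}$, with $\rho$ minimal. If $\rho>0$, this set extends to a graph in $M$ over a larger exterior domain, and that graph is planar by Lemma 3.9. So $\rho=0$ and $M$ is a hyperplane, contrary to $k\ge2$. Hence every end satisfies \eqref{asy}.

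As $M$ is properly embedded, it has two sides. By Theorem 2.3 we can choose $\nu$ so that $H\ge0$. Let $\Omega$ be the open side into which $\nu$ points. It lies just above the ends of type $+$ and just below those of type $-$. So the types alternate when the ends are ordered by height.

Suppose that an end $u_1$ of type $+$ lies immediately below an end $u_2$ of type $-$. Then $n\ge5$, and $\max_{|x|=R}u_1<\min_{|x|=R}u_2$ for large $R$. Choose a regular value $t$ of $x_{n+1}$ between these numbers. The set $M\cap\{|x|\le R\}$ is connected, so its slice at height $t$ is a nonempty closed hypersurface of the open ball. The sphere $\{|x|=R,\ x_{n+1}=t\}$ lies in $\Omega$. Hence, at a point of the slice where $|x|$ is largest, $A$ is negative definite on the tangent space of the slice. This contradicts $P\ge0$.

Thus $k=2$, and for some $R_1$ we have
$$\Omega\cap\{|x|\ge R_1\}=\{x_{n+1}>u_+(x)\}\cup\{x_{n+1}<u_-(x)\},$$
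where $u_\pm$ has type $\pm$. Below, $u$ stands for either $u_+$ or $-u_-$. We take $R_1$ so large that $u$ is elliptic and $u_r>0$ on $|x|\ge R_1$.

\smallskip
\emph{Step 2. A maximum principle on the ends.} Fix a horizontal direction, say $e_1$. A superscript $\lambda$ denotes reflection in the hyperplane $\{x_1=\lambda\}$. Let $D\subset\{x_1>\lambda\}$ be an open set on which $|x|,|x^\lambda|>R_1$. We claim that
\begin{equation}\label{PL}
u(x^\lambda)\le u(x)\ \text{ on }\partial D\quad\Longrightarrow\quad u(x^\lambda)\le u(x)\ \text{ on }D.
\end{equation}
By \eqref{asy}, the function $d=u(x^\lambda)-u(x)$ is $O(|x|^{1/2})$. For large $|x|$ it solves a uniformly elliptic equation $Ld:=a^{ij}d_{ij}+b^id_i=0$ with $|b|=o(1/|x|)$. Put $\ell=x_1-\lambda+\varepsilon|x|$ with $\varepsilon>0$ small. If $\rho$ is large, then on $D\cap\{|x|\ge\rho\}$,
$$L\ell^{3/4}=\tfrac34\ell^{-5/4}\big(\ell\,L\ell-\tfrac14a^{ij}\ell_i\ell_j\big)<0.$$
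Since $d=o(\ell^{3/4})$, a positive supremum of $d$ would be attained in $D\cap\{|x|\le\rho\}$. By Lemma 2.1, $d$ would then be a positive constant on a component of $D$, contrary to the boundary condition. This proves \eqref{PL}.

\smallskip
\emph{Step 3. Starting the reflection} (cf. \cite{Sc,HL}). Consider the statement
$$(\ast_\lambda)\qquad Z\in\Omega,\ Z_1>\lambda\quad\Longrightarrow\quad Z^\lambda\in\Omega.$$
Choose $\lambda_*>R_1$ such that $u(x)>\max_{|y|=R_1}u(y)$ for $|x|\ge\lambda_*$, on both ends. By the convex hull property, the part of the cylinder $|x|\le R_1$ above $\max_{|y|=R_1}u_+$ lies in $\Omega$, and so does the part below $\min_{|y|=R_1}u_-$. Together with \eqref{PL}, this proves $(\ast_\lambda)$ for $\lambda\ge\lambda_*$. For $\lambda\le-\lambda_*$ the statement fails at points just above the graph of $u_+$ over $|x|=R_1$.

Let $\lambda_0\in[-\lambda_*,\lambda_*]$ be the supremum of the $\lambda$ for which $(\ast_\lambda)$ fails. By continuity, $(\ast_{\lambda_0})$ holds. Define the contact set
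$$\mathcal C=\{Z\in M:\ Z_1\ge\lambda_0,\ Z^{\lambda_0}\in M,\ \nu(Z^{\lambda_0})\text{ is the reflection of }\nu(Z)\}.$$

\emph{Step 4. The set $\mathcal C$ contains an elliptic point.} Suppose not, so that $V=0$ on $\mathcal C$. Fix $R>R_1+2\lambda_*+2$. On both ends the continuous quotient $(u(x)-u(x^\lambda))/(x_1-\lambda)$ is positive for $\lambda=\lambda_0$, $|x|=R$, $x_1\ge\lambda$, because a zero would give an elliptic point of $\mathcal C$. It stays positive for $\lambda$ near $\lambda_0$. By \eqref{PL}, for these $\lambda$ the implication in $(\ast_\lambda)$ holds at all points with $|x|\ge R$. For large $T$ it also holds where $|x|\le R$ and $|x_{n+1}|\ge T$. So it can only fail in the cylinder $\mathcal Z=\{|x|<R,\ |x_{n+1}|<T\}$.

On $M\cap\{|x|\le R+1\}$ let $\varphi=C_1-|X|^2$, with $C_1$ so large that $\varphi\ge1$. Let $M_\varepsilon$ be the hypersurface $X+\varepsilon\varphi\nu$. Its shape operator is
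$$A_\varepsilon=A+\varepsilon(\nabla^2\varphi+\varphi A^2)+O(\varepsilon^2),\qquad\nabla^2\varphi=-2I-2\ip X\nu A.$$
By \eqref{conc} and $\tr(PA)=0$,
\begin{equation}\label{super}
F(A_\varepsilon)\le\varepsilon\Big(\frac{\varphi V}{(n-1)\sigma}-2\Big)+O(\varepsilon^2).
\end{equation}
Here $V/\sigma$ is extended by $0$ where $A=0$. It is continuous by \eqref{P}, and \eqref{super} holds at those points too. So $F(A_\varepsilon)<0$ over a fixed neighbourhood of $\mathcal C$, for all small $\varepsilon$.

Let $K_\varepsilon\subset\Omega$ be the compact set obtained from $\bar\Omega\cap\bar{\mathcal Z}$ by removing the collar $\{X+t\varphi\nu:0\le t<\varepsilon\}$. Take $\lambda_j\uparrow\lambda_0$ for which $(\ast_{\lambda_j})$ fails. Choose $\varepsilon_j\to0$ so that it fails at a point of $K_{\varepsilon_j}$. The reflection of $K_{\varepsilon_j}\cap\{x_1\ge\lambda\}$ lies in $\Omega$ for $\lambda=\lambda_0$, but not for $\lambda=\lambda_j$. Let $\lambda_j'$ be the largest $\lambda\leq\lambda_0$ for which it does not.

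At $\lambda_j'$ the reflected set lies in $\bar\Omega$, and it meets $M$ at the image of some point $Z_j$. This point is not on the reflecting hyperplane, not on $\partial\mathcal Z$, and not interior to $K_{\varepsilon_j}$. So $Z_j\in M_{\varepsilon_j}$, and the reflection of $M_{\varepsilon_j}$ touches $M$ from inside $\Omega$, with the same normal. As $F$ is nondecreasing, $F(A_{\varepsilon_j})\ge0$ at $Z_j$. But every limit point of the $Z_j$ belongs to $\mathcal C$. This contradicts \eqref{super}.

\smallskip
\emph{Step 5. Rotational symmetry.} By Step 4 and Lemma 2.1, the reflection in $\{x_1=\lambda_0\}$ maps an open set of elliptic points into $M$. By analytic continuation, it maps a component $W$ of the set of elliptic points onto a component $W'$.

The same argument applies to each direction $\xi\in\Sp^{n-1}$, with a hyperplane $\{\ip x\xi=\lambda\}$, $|\lambda|\le\lambda_*$. There are countably many pairs $(W,W')$. For each pair, the set of $\xi$ for which such a reflection maps $\bar W$ onto $\bar W'$ is closed. By Baire's theorem one of these sets has an interior point.

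For this pair, let $\mathcal G$ be the closed group of orientation-preserving horizontal rigid motions that preserve $\bar W$. It contains the product of any two of the reflections just found. The linear parts of these products generate $SO(n)$. The group contains no nontrivial translation, since $|A|\to0$ at infinity. So $\mathcal G\cong SO(n)$ is compact, and it is the group of rotations about a vertical axis. Hence $M$ is rotational near an elliptic point. By Example 3.1, it is a Schwarzschild hypersurface. \qed

\medskip
\noindent{\bf Proof of Theorem 1.4:}
It remains to prove \eqref{gap} for $k\ge2$. We count critical points of height functions as Chern and Lashof did \cite{CL}. Related counts for complete submanifolds appear in \cite{Zh,Z2}.

For almost every $a\in\Sp^n$, the function $f=\ip Xa$ is a Morse function and $a$ is not a limit normal of any end. By Lemma 3.4, $|\nabla f|\ge c>0$ outside a compact set, so Morse theory applies. For large $T$, the set $\{f\le-T\}$ lies in the ends and meets each of them. It therefore has at least $k$ components. Since $M$ is connected, $f$ has at least $k-1$ critical points of index one.

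Let $M_1$ be the open set of points at which, for one choice of the normal, $k_1,\dots,k_{n-1}>0>k_n$. This choice is unique because $n\ge3$. The area formula for the Gauss map gives
\begin{equation}\label{area}
\int_{M_1}|\det A|\,dv\ge(k-1)|\Sp^n|.
\end{equation}
On $M_1$ let $\kappa$ be the mean of $k_1,\dots,k_{n-1}$. Since the scalar curvature vanishes,
$$(n-1)\kappa|k_n|=\sum_{i<j<n}k_ik_j\le\frac{(n-1)(n-2)}2\kappa^2.$$
So $|k_n|\le(n-2)\kappa/2$, and $nH=(n-1)\kappa-|k_n|\ge n\kappa/2$. Therefore
\begin{equation}\label{det}
|\det A|\le\frac{n-2}2\kappa^n\le2^{n-1}(n-2)|H|^n,
\end{equation}
with equality only if $k_1=\dots=k_{n-1}=2H$ and $k_n=-(n-2)H$. Now \eqref{gap} follows from \eqref{area} and \eqref{det}.

If equality holds in \eqref{gap}, it holds in \eqref{det} throughout the nonempty open set $M_1$. There $M$ has a nonzero principal curvature of multiplicity $n-1$, and the other principal curvature is a function of it. By a theorem of do Carmo and Dajczer \cite[Theorem 4.2]{CD}, such a hypersurface is locally rotational when $n\geq3$. By Example 3.1, $M$ is a Schwarzschild hypersurface. The converse was checked in Example 3.1. \qed

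\begin{rem}
Finite total curvature cannot be dropped from Theorem 1.3, as cylinders over plane curves show. Lemmas 3.4 and 3.9 do not use embeddedness, but the reflection argument does. We do not classify the immersed examples for which the inequality \eqref{gap} is strict.
\end{rem}

\end{document}
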